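\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\ind}{ind}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Nil}{\mathcal N}
\newcommand{\Mod}{\mathcal M}
\newcommand{\Stein}{\mathcal X}
\newcommand{\F}{\mathrm F}

\begin{document}
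\title[Finiteness properties of linear groups over Leavitt path algebras]
{Finiteness properties of general linear groups\\ over Leavitt path algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the general linear groups over a purely infinite simple Leavitt path algebra of a finite graph over a finite field are of type~$\F_\infty$.
  So are their commutator subgroups.
  This covers the unit groups of the Leavitt algebras $L_k(1,d)$ for all finite fields~$k$.
  We view the algebra as a Cohn localisation of a finite hereditary algebra and study the poset of finite projective modules that localise to a given module.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Higman--Thompson groups and the topological full groups of shifts of finite type have linear analogues.
Each of these groups consists of units in a Leavitt path algebra that are sums of monomials, and its linear analogue is the group of all units.
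Recall that a group is of type~$\F_n$ if it has a classifying space with finite $n$-skeleton, and of type~$\F_\infty$ if this holds for all~$n$.
Brown~\cite{Brown} proved that the Higman--Thompson groups are of type~$\F_\infty$.
Matui~\cite{Matui} extended this to the full groups of irreducible shifts of finite type and their commutator subgroups.

Much less is known about the unit groups.
They became prominent when OpenAI found the first non-sofic group among the matrix groups over the Leavitt algebra $L_{\mathbb F_2}(1,2)$ (see the account in~\cite{Fournier-Facio}).
Khanh~\cite{Khanh} proved that the unit groups of this algebra and of one further Leavitt path algebra over~$\mathbb F_2$ are finitely presented, by identifying them with Steinberg groups.
We know of no earlier result that goes beyond type~$\F_2$.
This article determines the higher finiteness properties.
Our main result is Theorem~\ref{the:main}.
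Let $k$ be a finite field and let $E$ be a finite graph whose Leavitt path algebra $L=L_k(E)$ is purely infinite and simple.
Then every subgroup of $\GL_m(L)$ that contains the commutator subgroup is of type~$\F_\infty$, for all $m\ge1$.

First, in Section~\ref{sec:Leavitt}, we recall the facts about projective modules that we need and bring the graph into a convenient form.

In Section~\ref{sec:models}, we introduce models of projective modules.
The arguments of Brown and Matui use that any two bases have a common expansion, and this fails once linear combinations are allowed.
Our substitute uses that~$L$ is a Cohn localisation (see \cite{Bergman, AMP}): the generators~$e^*$ only serve to invert certain module maps.
We invert maps over a finite hereditary algebra, in the spirit of Schofield~\cite{Schofield}.
A model of an $L$-module is a finite projective module over this algebra that localises to it.
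Models have finite automorphism groups.

Section~\ref{sec:stable} shows that the poset of models becomes contractible after adding free summands.
The argument is akin to the proof of Quillen's Resolution Theorem~\cite{Quillen:K}.
In Section~\ref{sec:Morse}, we show that the Borel construction of this poset has finite skeleta.
Here we use the method of Stein~\cite{Stein} and the Morse theory of Bestvina and Brady~\cite{BB}.

Section~\ref{sec:frames} proves that a complex of split frames is contractible.
Such complexes were used by Charney~\cite{Charney} for homological stability, and frames over $L_{\mathbb F_2}(1,2)$ are also used in~\cite{Khanh}.

Section~\ref{sec:main} contains the main theorem.
The stabilisers of frames are groups of the same kind as the one we study.
So Brown's criterion would assume what we want to prove for the vertex stabilisers.
The poset of models removes this circularity.
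It shows that the inclusion of a vertex stabiliser factors through a space with finite skeleta, and this suffices for an induction.

Finally, in Section~\ref{sec:examples}, we apply the theorem to Leavitt algebras and to simple groups with property~(T).

The field must be finite, since otherwise the groups are not even finitely generated.
Our proof also needs submodules of projective modules to be projective.
Therefore, it does not cover integer coefficients or graphs of higher rank.

\section{Leavitt path algebras and their projective modules}
\label{sec:Leavitt}

In this section, we fix notation and reduce to graphs with many edges.
Throughout Sections \ref{sec:Leavitt}--\ref{sec:main}, $k$ is a finite field.
Modules over Leavitt path algebras are right modules.

Let $E$ be a finite graph without sinks, with vertices~$E^0$, edges~$E^1$ and source and range maps $s,r$.
The algebra $L=L_k(E)$ is generated by orthogonal idempotents $v\in E^0$ with sum~$1$ and elements $e\in s(e)Lr(e)$ and $e^*\in r(e)Ls(e)$ for $e\in E^1$, subject to
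\[
  e^*f=\delta_{e,f}\,r(e),\qquad v=\sum_{s(e)=v}ee^*.
\]
It is spanned by the monomials~$\mu\nu^*$ for paths $\mu,\nu$.
It is $\Z$-graded by the difference of their lengths, and the paths are linearly independent in~$L$ (see~\cite{AAS}).
Let~$A$ be the adjacency matrix, whose $(v,w)$-entry counts the edges from~$v$ to~$w$.

A unital ring is \emph{purely infinite simple} if it is nonzero, is not a division ring, and for each $a\neq0$ there are $x,y$ with $xay=1$.
A finite graph with purely infinite simple Leavitt path algebra has no sinks.

\begin{proposition}
  \label{pro:facts}
  Let $L$ be purely infinite simple and let $P\neq0$ and~$Q$ be finitely generated projective $L$-modules.
  \begin{enumerate}
  \item There is a module $C\neq0$ with $P\cong Q\oplus C$.
  \item If $Q\neq0$ and $[P]=[Q]$ in $K_0(L)$, then $P\cong Q$.
  \item $P$ is a finite direct sum of modules of the form~$vL$ with $v\in E^0$.
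  \item The abelianisation of $\Aut_L(P)$ is $K_1(L)$.
    This group is finitely generated, and its rank is the nullity of $A-1$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Statements (1), (2) and the first half of~(4) are in \cite[Sections 1--2]{AGP}.
  For~(4), apply them to the purely infinite simple ring $\operatorname{End}_L(P)$.
  Statement~(3) is \cite[Theorem~3.5]{AMP}.
  By~\cite{ABC}, $K_1(L)$ is the direct sum of $\ker(1-A^t)$ and the finite group $\operatorname{coker}(1-A^t)\otimes k^\times$.
\end{proof}

\begin{lemma}
  \label{lem:positive}
  If $L_k(E)$ is purely infinite simple, then it is Morita equivalent to $L_k(E')$ for a finite graph~$E'$ whose adjacency matrix~$A'$ is such that all entries of $A'-1$ are strictly positive.
\end{lemma}

\begin{proof}
  We apply elementary row and column operations to $(A-1)\oplus(-1)\oplus(-1)$.
  First turn it into $(A-1)\oplus1\oplus1$.
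  Then add the last column to all others, so that the last row consists of ones.
  Then add large multiples of this row to all other rows.
  The result~$B'$ has strictly positive entries.
  Let~$E'$ have the adjacency matrix $A'=1+B'$.
  This graph is strongly connected and not a cycle, so $L_k(E')$ is purely infinite simple.
  The matrices $1-A$ and $1-A'$ have the same determinant and isomorphic cokernels.
  By \cite[Theorem~1.25]{ALPS}, this implies Morita equivalence.
\end{proof}

Until the proof of Theorem~\ref{the:main}, we assume that \emph{all entries of $B\coloneqq A-1$ are strictly positive}.
The letters $P$ and~$C$ denote finitely generated projective $L$-modules.
We write elements of~$\Z^{E^0}$ as rows.
The standard basis vectors are~$\delta_v$, and $|p|$ is the sum of the entries of~$p$.

\begin{definition}
  A \emph{basis} of~$P$ is a finite family of elements $b_i\in Pv_i$ with $v_i\in E^0$ such that the map $\bigoplus v_iL\to P$, $(x_i)\mapsto\sum b_ix_i$, is bijective.
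  We say that $b_i$ lies \emph{at}~$v_i$.
  An \emph{expansion at~$v$} replaces a basis element~$b$ at~$v$ by the elements~$be$ with $s(e)=v$.
\end{definition}

Bases exist by Proposition~\ref{pro:facts}, and an expansion of a basis is a basis.
An expansion at~$v$ adds $\delta_vB$ to the vector that counts the basis elements at each vertex.
So it strictly increases every entry of this vector.

\section{Models of projective modules}
\label{sec:models}

In this section, we describe $L$-modules through representations of a finite quiver without oriented cycles.
We define models and an index that compares two of them.

\subsection{A finite hereditary algebra}

A \emph{representation}~$X$ consists of $k$-vector spaces $X^0=\bigoplus_{v}X^0_v$ and $X^1=\bigoplus_{v}X^1_v$ with linear maps
\[
  z\colon X^0_v\to X^1_v\quad(v\in E^0),\qquad
  e\colon X^0_{s(e)}\to X^1_{r(e)}\quad(e\in E^1).
\]
Elements of~$X^i$ are said to have \emph{level}~$i$.
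Representations are the modules over the path algebra of a bipartite quiver.
Hence subrepresentations of projective representations are projective.
The indecomposable projectives are $Q_v$ and~$R_v$, which are freely generated by one element at~$v$ of level $0$ and~$1$, respectively.
The maps $z$ and~$e$ define exact sequences
\begin{equation}
  \label{eq:ST}
  0\to R_v\to Q_v\to S_v\to0,\qquad
  0\to\bigoplus_{s(e)=v}R_{r(e)}\to Q_v\to T_v\to0.
\end{equation}
Let~$\Nil$ be the category of representations that have a finite filtration with factors among the $S_v$ and~$T_v$.

An $L$-module~$M$ gives a representation~$\widetilde M$ with $\widetilde M^0_v=\widetilde M^1_v=Mv$.
Here $z$ is the identity and $e$ acts by right multiplication.

\begin{lemma}
  \label{lem:Nil}
  The category~$\Nil$ is closed under kernels, cokernels and extensions.
  It is an Abelian category of finite length whose simple objects are the $S_v$ and~$T_v$.
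  If $N\in\Nil$ and $M$ is an $L$-module, then $\Hom(N,\widetilde M)=0$ and $\Ext^1(N,\widetilde M)=0$.
\end{lemma}

\begin{proof}
  Both $S_v$ and~$T_v$ are generated by their level~$0$ parts, which are one-dimensional and lie at~$v$.
  The map~$z$ kills the generator of~$S_v$ but not that of~$T_v$.
  The edges kill the generator of~$T_v$ but not that of~$S_v$.
  So these representations have endomorphism ring~$k$, and there are no nonzero maps between different ones.
  This implies the first two claims by Ringel's simplification process \cite[Section~1.2]{Ringel}.

  The functor $\Hom(-,\widetilde M)$ turns the injections in~\eqref{eq:ST} into the identity of~$Mv$ and the map $Mv\to\bigoplus_{s(e)=v}Mr(e)$, $b\mapsto(be)$.
  The latter has the inverse $(b_e)\mapsto\sum b_ee^*$.
  This gives the last claim for $S_v$ and~$T_v$, and hence for all of~$\Nil$.
\end{proof}

\subsection{Models and admissible subrepresentations}

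\begin{definition}
  A finite subrepresentation $X\subseteq\widetilde P$ is \emph{universal} if the restriction map $\Hom_L(P,M)\to\Hom(X,\widetilde M)$ is bijective for all $L$-modules~$M$.
  A \emph{model} of~$P$ is a universal subrepresentation that is projective.
  A subrepresentation $X\subseteq\widetilde P$ is \emph{admissible} if it contains a model~$Y$ with $X/Y\in\Nil$.
\end{definition}

If $X\subseteq X'\subseteq\widetilde P$ and $X'/X\in\Nil$, then Lemma~\ref{lem:Nil} shows that $X$ is universal if and only if $X'$ is.
In particular, admissible subrepresentations are universal.

By the Yoneda Lemma, a finite projective subrepresentation is a model if and only if its free generators form a basis of~$P$.
Conversely, take a basis and assign a level to each of its elements.
These elements freely generate a model because vertices and edges are linearly independent in~$L$.
We write $Y(\mathbf b)$ for the model in which all elements of the basis~$\mathbf b$ have level~$0$.
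It follows that an isomorphism between two models of~$P$ extends uniquely to an automorphism of~$P$.
Also, a direct sum decomposition of a model comes from a decomposition of~$P$ and models of the summands.

\begin{lemma}
  \label{lem:exhaust}
  Let $Y$ be a model of~$P$.
  Any finite subrepresentation of~$\widetilde P$ is contained in a subrepresentation $X\supseteq Y$ with $X/Y\in\Nil$.
\end{lemma}

\begin{proof}
  Taking direct sums, we may assume that $P=vL$ and that $Y$ is generated by~$v$, at level $0$ or~$1$.
  Let $\Lambda_j$ be the span of the paths with source~$v$ of length at most~$j$, with $\Lambda_{-1}=0$.
  Let $X_j$ be the subrepresentation with $X_j^0=\Lambda_j$ and $X_j^1=\Lambda_{j+1}$.
  Then $Y$ is $X_{-1}$ or~$X_0$.
  The quotient $X_j/X_{j-1}$ is the direct sum of the $S_{r(\mu)}$ for the paths~$\mu$ with source~$v$ of length~$j$.
  So $X_j/Y\in\Nil$ for $j\ge0$.

  Let $D_j$ be the span of the monomials $\mu\nu^*\in vL$ where $\mu$ and~$\nu$ have length at most~$j$.
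  The spaces $D_j$ and $D_j+\Lambda_{j+1}$ form a subrepresentation $X'_j\supseteq X_j$.
  The grading gives $D_j\cap\Lambda_{j+1}=\Lambda_j$.
  Hence both levels of $X'_j/X_j$ are $D_j/\Lambda_j$, and $z$ is the identity.
  Filter this space by the length of~$\nu$.
  The edges act by zero on the factors, so these are direct sums of copies of the~$T_w$.
  Thus $X'_j/Y\in\Nil$.
  The increasing union of the~$X'_j$ is~$\widetilde P$.
\end{proof}

\begin{lemma}
  \label{lem:submodels}
  Let $X$ be admissible.
  A subrepresentation $Y\subseteq X$ is a model if and only if $Y$ is projective and $X/Y\in\Nil$.
\end{lemma}

\begin{proof}
  If $X/Y\in\Nil$, then $Y$ is universal.
  This gives one direction.
  Conversely, let $Y$ be a model.
  Choose a model $Y'\subseteq X$ with $X/Y'\in\Nil$.
  Lemma~\ref{lem:exhaust} gives $X\subseteq X_1\subseteq X_2$ with $X_1/Y\in\Nil$ and $X_2/Y'\in\Nil$.
  Then $X_2/X\in\Nil$ because it is the cokernel of $X/Y'\to X_2/Y'$.
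  So the kernel $X/Y$ of $X_1/Y\to X_2/X$ belongs to~$\Nil$.
\end{proof}

Models are admissible.
So if $Y'\subseteq Y''$ are models, then $Y''/Y'\in\Nil$.
The models between them correspond exactly to the subobjects of $Y''/Y'$ in~$\Nil$.

\subsection{The index}

For $N\in\Nil$, let $t(N)\in\N^{E^0}$ list the multiplicities of the composition factors~$T_v$.
Given two models $Y,Y'$ of~$P$, choose an admissible~$X$ containing both and put
\[
  [Y':Y]\coloneqq t(X/Y)-t(X/Y')\in\Z^{E^0}.
\]
This does not change when we enlarge~$X$.
So it is independent of~$X$ by Lemma~\ref{lem:exhaust}.
It is invariant under $\Aut_L(P)$ and additive for direct sums, and it satisfies $[Y'':Y]=[Y'':Y']+[Y':Y]$.

For a finite representation~$X$, let $\alpha(X)$ and~$\beta(X)$ be the dimension vectors of $X^0$ and~$X^1$.
Put $\rho(X)\coloneqq\beta(X)-\alpha(X)A$.
This is additive in exact sequences, and
\[
  \rho(Q_v)=\rho(R_v)=\delta_v,\qquad\rho(S_v)=0,\qquad\rho(T_v)=-\delta_vB.
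\]
Hence two models satisfy
\begin{equation}
  \label{eq:rank}
  \rho(Y)=\rho(Y')+[Y':Y]\,B.
\end{equation}
The multiplicities of the summands $Q_v$ and~$R_v$ in a model~$Y$ are given by $\alpha(Y)$ and $\rho(Y)-\alpha(Y)$, respectively.

Let $\mathbf b'$ be the expansion of a basis~$\mathbf b$ at an element at~$v$.
Give the new basis elements level~$1$ and the others level~$0$.
This defines a model~$Y'$ with
\begin{equation}
  \label{eq:zigzag}
  Y(\mathbf b)\supseteq Y'\subseteq Y(\mathbf b').
\end{equation}
The two quotients are $T_v$ and $\bigoplus_{s(e)=v}S_{r(e)}$.
So $[Y(\mathbf b):Y(\mathbf b')]=\delta_v$.

\begin{definition}
  The \emph{index} of $g\in\Aut_L(P)$ is $\ind(g)\coloneqq[Y:gY]$ for a model~$Y$.
  Let $\Gamma(P)$ be the set of automorphisms of index~$0$.
\end{definition}

\begin{lemma}
  \label{lem:index}
  Let $P\neq0$.
  The index is independent of~$Y$, and it is a surjective homomorphism $\Aut_L(P)\to\{p\in\Z^{E^0}:pB=0\}$.
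  Two models $Y,Y'$ with $[Y':Y]=0$ and $\alpha(Y)=\alpha(Y')$ belong to the same $\Gamma(P)$-orbit.
\end{lemma}

\begin{proof}
  Invariance and the cocycle identity show that $\ind$ is a well-defined homomorphism.
  Equation~\eqref{eq:rank} gives $\ind(g)B=0$.
  If $[Y':Y]B=0$ and $\alpha(Y)=\alpha(Y')$, then $Y\cong Y'$ by~\eqref{eq:rank}.
  So $Y=gY'$ for an automorphism~$g$, and $\ind(g)=[Y':Y]$.
  This implies the last claim.

  Now let $pB=0$ and write $p=p^+-p^-$ with $p^\pm\in\N^{E^0}$.
  There is a basis~$\mathbf b$ with elements at all vertices, and expansions preserve this property.
  So there are bases $\mathbf b^\pm$ with $[Y(\mathbf b):Y(\mathbf b^\pm)]=p^\pm$.
  The models $Y(\mathbf b^\pm)$ have the same vector $\alpha=\rho$ by~\eqref{eq:rank}.
  The previous paragraph now gives an automorphism of index~$p$.
\end{proof}

\section{The poset of models and its stabilisation}
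\label{sec:stable}

We show that any finite set of models may be coned off after adding a free summand to the module.
Then we absorb all these summands into a single copy of~$L$.

We identify a poset with its order complex.
We use the standard facts that comparable poset maps are homotopic, and that a poset map~$\theta$ is a homotopy equivalence if all fibres $\{x:\theta(x)\le y\}$ are contractible (see \cite[Section~1]{Quillen:poset}).

\begin{definition}
  Fix a model~$Y_*$ of~$P$ and put $p(Y)\coloneqq[Y_*:Y]$.
  Let $\Mod(P,Y_*)$ be the set of models~$Y$ of~$P$ with $p(Y)\in\N^{E^0}$, ordered by inclusion.
\end{definition}

The group $\Gamma(P)$ acts on $\Mod(P,Y_*)$.
If a model belongs to $\Mod(P,Y_*)$, then so do all models contained in it.

Let $\Sigma\cong\bigoplus_vQ_v$ be the model of~$L$ generated by the vertices at level~$0$.
Put $\Mod_j\coloneqq\Mod(P\oplus L^j,Y_*\oplus\Sigma^j)$.
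The maps $\Mod_j\to\Mod_{j+1}$, $Y\mapsto Y\oplus\Sigma$, are $\Gamma(P)$-equivariant.

\begin{proposition}
  \label{pro:telescope}
  The mapping telescope of $\Mod_0\to\Mod_1\to\Mod_2\to\dotsb$ is contractible.
\end{proposition}

\begin{proof}
  It suffices to show that any finite subposet $K\subseteq\Mod_i$ becomes null-homotopic in some~$\Mod_j$.
  Replacing $P$ by $P\oplus L^i$, we may assume $i=0$.
  Choose an admissible~$X$ that contains $Y_*$ and all members of~$K$.
  Then $N\coloneqq X/Y_*$ belongs to~$\Nil$, so it is generated by its level~$0$ part.
  Hence there is a surjection $\pi\colon\Sigma^j\to N$ for some~$j$.
  Define
  \[
    q\colon X\oplus\Sigma^j\to N,\qquad(x,y)\mapsto(x+Y_*)+\pi(y).
  \]
  Its kernel~$Z$ is an extension of $\Sigma^j$ by~$Y_*$.
  So $Z$ is projective, and it is a model of $P\oplus L^j$ by Lemma~\ref{lem:submodels}.
  We have $[Y_*\oplus\Sigma^j:Z]=t(N)-t(N)=0$, so $Z\in\Mod_j$.

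  Let $Y\in K$.
  The restriction of~$q$ to $Y\oplus\Sigma^j$ is surjective because $\pi$ is.
  Its kernel $(Y\oplus\Sigma^j)\cap Z$ is projective as a subrepresentation of~$Z$.
  So it is a model by Lemma~\ref{lem:submodels}, and it belongs to~$\Mod_j$.
  The inclusions
  \[
    Y\oplus\Sigma^j\supseteq(Y\oplus\Sigma^j)\cap Z\subseteq Z
  \]
  give a homotopy from the map $K\to\Mod_j$ to a constant map.
\end{proof}

\begin{proposition}
  \label{pro:corner}
  There is a contractible $\Gamma(P)$-space~$\mathcal T$ with a $\Gamma(P)$-equivariant map $\mathcal T\to\Mod(P\oplus L,Y_*\oplus\Sigma)$.
\end{proposition}

\begin{proof}
  Let $\mathcal T$ be the telescope in Proposition~\ref{pro:telescope}.
  We construct decompositions $L=L^j\oplus P_j$ and nonempty bases~$\mathbf c_j$ of~$P_j$.
  Start with $P_0=L$ and the basis of vertices.
  Given~$\mathbf c_j$, let $\mathbf c'_j$ be an expansion of it.
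  This increases the number of basis elements at each vertex.
  So we may remove one element at each vertex from~$\mathbf c'_j$ and retain a nonempty family~$\mathbf c_{j+1}$.
  The removed elements span a copy of~$L$, and we let $P_{j+1}$ be the span of~$\mathbf c_{j+1}$.
  Thus $P_j=L\oplus P_{j+1}$ and $Y(\mathbf c'_j)=\Sigma\oplus Y(\mathbf c_{j+1})$.

  The index $[\Sigma:\Sigma^j\oplus Y(\mathbf c_j)]$ is a sum of $j$ vectors~$\delta_v$.
  Hence
  \[
    f_j\colon\Mod_j\to\Mod(P\oplus L,Y_*\oplus\Sigma),\qquad Y\mapsto Y\oplus Y(\mathbf c_j),
  \]
  is a well-defined equivariant poset map.
  It satisfies $f_{j+1}(Y\oplus\Sigma)=Y\oplus Y(\mathbf c'_j)$.
  Adding~$Y$ to the inclusions~\eqref{eq:zigzag} for $\mathbf c_j$ and~$\mathbf c'_j$ gives an equivariant homotopy between $f_j$ and $f_{j+1}(-\oplus\Sigma)$.
  These maps and homotopies define the required map on~$\mathcal T$.
\end{proof}

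\section{Morse theory on the poset of models}
\label{sec:Morse}

Fix $P$ and~$Y_*$, and abbreviate $\Mod=\Mod(P,Y_*)$ and $\Gamma=\Gamma(P)$.
For a $\Gamma$-space~$X$, let $X_{h\Gamma}\coloneqq E\Gamma\times_\Gamma X$ be its Borel construction.
We are going to show that $\Mod_{h\Gamma}$ has finite skeleta up to homotopy.
This needs no information about the connectivity of~$\Mod$ itself.

\subsection{Elementary chains and descending links}

A chain $Y_0\subset\dotsb\subset Y_q$ in~$\Mod$ is \emph{elementary} if $Y_q/Y_0$ is semisimple in~$\Nil$.
The elementary chains form a $\Gamma$-invariant subcomplex $\Stein\subseteq\Mod$.

\begin{lemma}
  \label{lem:Stein}
  The inclusion $\Stein\to\Mod$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
  We obtain $\Mod$ from~$\Stein$ by attaching the closed intervals $[Y',Y'']$ for which $N\coloneqq Y''/Y'$ is not semisimple, in order of increasing length of~$N$.
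  Each is contractible and is attached along the suspension of the open interval.
  The open interval is the poset of proper nonzero subobjects $N'$ of~$N$ in~$\Nil$.
  The socle $\operatorname{soc}N$ belongs to it, and $N'\supseteq N'\cap\operatorname{soc}N\subseteq\operatorname{soc}N$ contracts it.
\end{proof}

Fix an irrational number $\varepsilon\in(0,1)$ and define the \emph{height}
\[
  h(Y)\coloneqq|p(Y)|+\varepsilon\,|\alpha(Y)|.
\]
It is $\Gamma$-invariant, and it takes finitely many values below any bound.
If $Y'\subsetneq Y''$ and $Y''/Y'$ has length~$\ell$, then
\begin{equation}
  \label{eq:height}
  h(Y')-h(Y'')=|t(Y''/Y')|-\varepsilon\ell\neq0.
\end{equation}
So adjacent vertices have different heights.
The height drops if we pass to a smaller model with quotient~$S_v$ or to a larger model with quotient~$T_v$.
The \emph{descending link} of~$Y$ is the full subcomplex of its link in~$\Stein$ on the vertices of smaller height.

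Let $\mathcal J(Y)$ be the set of pairs $(Y',Y'')\neq(Y,Y)$ in~$\Mod$ with the following properties: $Y'\subseteq Y\subseteq Y''$, the quotient $Y''/Y'$ is semisimple, $Y/Y'$ is a sum of copies of the~$S_v$, and $Y''/Y$ is a sum of copies of the~$T_v$.
We order these pairs by inclusion of the intervals $[Y',Y'']$.
The minimal elements are called \emph{atoms}.
A \emph{lower atom} is a pair $(Y',Y)$ with $Y/Y'\cong S_v$.
An \emph{upper atom} is a pair $(Y,Y'')$ with $Y''/Y\cong T_v$.

If a finite nonempty set of atoms $(Y'_i,Y''_i)$ has an upper bound in~$\mathcal J(Y)$, then $(\bigcap Y'_i,\sum Y''_i)$ is its least upper bound.
Let $\mathcal A(Y)$ be the simplicial complex whose simplices are these bounded sets of atoms.

\begin{lemma}
  \label{lem:link}
  The descending link of~$Y$ is homotopy equivalent to $\mathcal A(Y)$.
\end{lemma}

\begin{proof}
  Let $\mathcal I$ be the poset of pairs $(Y',Y'')\neq(Y,Y)$ in~$\Mod$ such that $Y'\subseteq Y\subseteq Y''$, the quotient $Y''/Y'$ is semisimple, and $h(Y'),h(Y'')\le h(Y)$.
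  Map a simplex~$\sigma$ of the descending link to the minimum and maximum of $\sigma\cup\{Y\}$.
  This is a poset map from the face poset to~$\mathcal I$.
  Its fibre below $(Y',Y'')$ consists of the chains of models in $[Y',Y'']$ that are comparable to~$Y$ and have smaller height.
  These form a cone, with apex $Y'$ if $Y'\neq Y$ and with apex~$Y''$ otherwise.
  So the map is a homotopy equivalence.

  Let $(Y',Y'')\in\mathcal I$.
  By~\eqref{eq:height}, $Y/Y'$ has a factor~$S_v$ unless it is zero, and $Y''/Y$ has a factor~$T_v$ unless it is zero.
  Shrink the interval so as to keep only the factors~$S_v$ of $Y/Y'$ and the factors~$T_v$ of $Y''/Y$.
  This is an order-preserving retraction $\mathcal I\to\mathcal J(Y)$ that lies below the identity.
  So it is a homotopy equivalence.

  Finally, $\mathcal J(Y)$ is covered by the subposets of elements above the various atoms.
  Each nonempty finite intersection of them has a least element.
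  The nerve of this cover is~$\mathcal A(Y)$, so the Nerve Lemma finishes the proof.
\end{proof}

\subsection{Connectivity of the descending links}

A simplicial complex is \emph{$N$-conic} if, for any set~$F$ of at most~$N$ vertices, there is a vertex~$a$ such that $\sigma\cup\{a\}$ is a simplex for all simplices $\sigma\subseteq F$ and for $\sigma=\emptyset$.
The following lemma is known with better bounds (see~\cite{Barmak}).

\begin{lemma}
  \label{lem:conic}
  For each~$n$ there is~$N$ such that all $N$-conic complexes are $n$-connected.
\end{lemma}

\begin{proof}
  Put $N_{-1}=1$, $N_q=(q+1)(N_{q-1}+1)+1$ and $N=N_n$.
  Take a simplicial map from a triangulated sphere of dimension at most~$n$ to an $N$-conic complex.
  We extend it to the cone on the sphere, sending the apex to any vertex.
  By induction on~$q$, we arrange that the cone on each $q$-simplex is mapped to a full subcomplex with at most~$N_q$ vertices.
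  Indeed, the boundary of such a cone is mapped to a full subcomplex with at most $N_q-1$ vertices.
  The map on the boundary becomes null-homotopic after adding one vertex.
\end{proof}

\begin{lemma}
  \label{lem:atoms}
  For each~$N$ there is~$H$ such that $\mathcal A(Y)$ is $N$-conic if $h(Y)>H$.
\end{lemma}

\begin{proof}
  Let $F$ be a set of at most~$N$ atoms.
  In this proof, a number is called bounded if it has a bound depending only on $N$ and~$E$.
  Write $Y=\bigoplus_UU\otimes M_U$, where $U$ runs through the $Q_v$ and~$R_v$, and the $M_U$ are vector spaces.

  A lower atom is given by the kernel of a map $Y\to S_w$.
  So there are subspaces $M'_U\subseteq M_U$ of bounded codimension such that $U\otimes M'_U$ lies in all these kernels for atoms in~$F$.
  An upper atom is obtained by adjoining an element $b\in Pw$ to both levels of~$Y$, where $be\in Y^1$ for all edges~$e$.
  Choose such an element~$b$ for each upper atom in~$F$.
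  There are subspaces $M''_U\subseteq M_U$ of bounded dimension such that all the products~$be$ lie in $\bigoplus U\otimes M''_U$.

  Let $V$ be $Q_v$ or $\bigoplus_{s(e)=v}R_{r(e)}$ for a vertex~$v$.
  There is a bounded number~$c$ with the following property.
  If each indecomposable summand~$U$ of~$V$ has $\dim M_U\ge c$, then
  \[
    Y=Y_1\oplus Y_2,\qquad
    Y_1\supseteq\bigoplus U\otimes M''_U,\qquad
    V\cong Y_2\subseteq\bigoplus U\otimes M'_U.
  \]
  To see this, choose subspaces of the~$M'_U$ of the required dimensions that meet~$M''_U$ trivially, and complements that contain~$M''_U$.
  Let $P=P_1\oplus P_2$ be the corresponding decomposition.
  The elements $b=\sum_e(be)e^*$ above lie in~$P_1$.
  So each atom in~$F$ changes only the summand~$Y_1$.
  Hence the least upper bound of a simplex $\sigma\subseteq F$ has the form $(Y'_1\oplus Y_2,Y''_1\oplus Y_2)$ for models $Y'_1\subseteq Y_1\subseteq Y''_1$ of~$P_1$.
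  For $\sigma=\emptyset$, we put $Y'_1=Y''_1=Y_1$.

  First assume that $\alpha(Y)$ has an entry $\alpha(Y)_v\ge c$.
  Take $V=Q_v$ and let $Y'_2\subset Y_2$ be a model with quotient~$S_v$.
  Let $a$ be the lower atom $(Y_1\oplus Y'_2,Y)$.
  Then $(Y'_1\oplus Y'_2,Y''_1\oplus Y_2)$ is an upper bound for $\sigma\cup\{a\}$.

  Now assume that all entries of $\alpha(Y)$ are less than~$c$.
  If $H$ is large enough, then $p(Y)_v>N+2c$ for some~$v$.
  Since $p(Y)\ge0$ and $B$ is strictly positive, \eqref{eq:rank} shows that all entries of $\rho(Y)$ exceed~$2c$.
  So each~$R_w$ occurs at least $c$ times in~$Y$.
  Take $V=\bigoplus_{s(e)=v}R_{r(e)}$ and let $b_e$ be the generators of~$Y_2$.
  The element $\sum b_ee^*$ is a basis of~$P_2$.
  At level~$0$, it generates a model $Y''_2\supset Y_2$ with quotient~$T_v$.
  The quotient $Y''_1/Y_1$ has length at most~$N$, and $p(Y)_v>N$.
  Hence
  \[
    p(Y''_1\oplus Y''_2)=p(Y''_1\oplus Y_2)-\delta_v\in\N^{E^0}.
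  \]
  So $a=(Y,Y_1\oplus Y''_2)$ is an upper atom, and $(Y'_1\oplus Y_2,Y''_1\oplus Y''_2)$ is an upper bound for $\sigma\cup\{a\}$ in $\mathcal J(Y)$.
\end{proof}

\begin{proposition}
  \label{pro:finite}
  For each~$n$, the space $\Mod_{h\Gamma}$ is homotopy equivalent to a CW complex with finite $n$-skeleton.
\end{proposition}

\begin{proof}
  Let $\Stein_{\le H}$ be the full subcomplex of~$\Stein$ on the vertices of height at most~$H$.
  It has finitely many $\Gamma$-orbits of vertices by Lemma~\ref{lem:index}.
  A simplex is a chain of subrepresentations of its largest vertex, which is finite.
  So there are finitely many orbits of simplices.
  The stabiliser of a model embeds into its finite automorphism group.
  Hence $(\Stein_{\le H})_{h\Gamma}$ is homotopy equivalent to a CW complex with finite skeleta.

  By Lemmas \ref{lem:link}--\ref{lem:atoms}, we may choose~$H$ so that the descending links of all vertices of height greater than~$H$ are $n$-connected.
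  Adding these vertices in order of height cones off their descending links (compare~\cite{BB}).
  So the inclusion $\Stein_{\le H}\to\Stein$ is $(n+1)$-connected.
  The same holds for $\Stein_{\le H}\to\Mod$ by Lemma~\ref{lem:Stein}, and then for the map of Borel constructions.
  Thus $\Mod_{h\Gamma}$ arises from $(\Stein_{\le H})_{h\Gamma}$, up to homotopy, by attaching cells of dimension at least $n+2$.
\end{proof}

\section{The complex of split frames}
\label{sec:frames}

In this section, we construct a contractible complex on which $\Gamma(P)$ acts with one orbit in each dimension.

\begin{definition}
  Let $P\neq0$.
  A \emph{split frame} is a finite set $\sigma=\{(u_0,\varphi_0),\dotsc,(u_q,\varphi_q)\}$ in $P\times\Hom_L(P,L)$ with $\varphi_i(u_j)=\delta_{i,j}$ and $C_\sigma\coloneqq\bigcap\ker\varphi_i\neq0$.
  The split frames are the simplices of a complex $W(P)$.
  An element $w\in P$ is \emph{primitive} if $(w,\psi)$ is a vertex of $W(P)$ for some~$\psi$.
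\end{definition}

A split frame gives a decomposition $P=\bigoplus u_iL\oplus C_\sigma$.
Let $\pi_\sigma\colon P\to C_\sigma$ be the projection.
The link of~$\sigma$ is $W(C_\sigma)$.

\begin{lemma}
  \label{lem:general_position}
  Let $\pi_j\colon P\to C_j$ be finitely many surjections onto nonzero projective modules.
  There is $w\in P$ such that all $\pi_j(w)$ are primitive.
\end{lemma}

\begin{proof}
  By Proposition~\ref{pro:facts}, there are $w_j\in P$ and $\psi_j\colon C_j\to L$ with $\psi_j\pi_j(w_j)=1$.
  Put $a_{ji}\coloneqq\psi_j\pi_j(w_i)$.
  The graph has uncountably many infinite paths, and each tail equivalence class is countable.
  So we may choose pairwise tail inequivalent infinite paths~$\xi_j$.
  Let $\omega_j$ be initial segments of them.
  If $\omega_j^*\mu\nu^*\omega_i\neq0$ for arbitrarily long segments, then $\xi_j=\mu\eta$ and $\xi_i=\nu\eta$ for an infinite path~$\eta$, so that $i=j$.
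  Hence for long segments, the nonzero idempotents $f_j\coloneqq\omega_j\omega_j^*$ satisfy $f_ja_{ji}f_i=0$ for all $i\neq j$.

  Choose $x_j,y_j\in L$ with $x_jf_jy_j=1$ and put $w'\coloneqq\sum w_if_iy_i$.
  Then $x_jf_j\psi_j\pi_j(w')=1$ for all~$j$.
  So $\pi_j(w')$ freely generates a direct summand of~$C_j$.
  Let $y\in L$ be primitive.
  Then $w=w'y$ has the required property.
\end{proof}

We use the following standard link argument \cite[Proposition~2.1]{HV}.
Let $K'$ be a full subcomplex of a simplicial complex~$K$.
Assume that, for each simplex~$\sigma$ without vertices in~$K'$, the intersection of~$K'$ with the link of~$\sigma$ is $(n-1)$-connected.
Then the pair $(K,K')$ is $n$-connected.

\begin{proposition}
  \label{pro:frames}
  The complex $W(P)$ is contractible for all $P\neq0$.
\end{proposition}

\begin{proof}
  It is nonempty by Proposition~\ref{pro:facts}.
  Let $n\ge0$ and assume that $W(P)$ is $(n-1)$-connected for all $P\neq0$.
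  We prove that it is $n$-connected.

  Let $w\in P$ be primitive.
  Let $W^+(P,w)$ consist of the frames~$\sigma$ for which $\pi_\sigma(w)$ is primitive in~$C_\sigma$.
  This says that the $u_i$ together with~$w$ freely generate a proper direct summand, so it defines a subcomplex.
  Let $W(P,w)$ be its full subcomplex on the vertices $(u,\varphi)$ with $\varphi(w)=0$.
  Choose~$\psi$ with $\psi(w)=1$.
  The full subcomplex of $W(P,w)$ on the vertices with $\psi(u)=0$ is $W(\ker\psi)$, the link of $(w,\psi)$ in $W(P)$.

  Let $\sigma$ be a simplex of $W(P,w)$ without vertices in $W(\ker\psi)$.
  Then $w$ is a primitive element of~$C_\sigma$.
  So $C_\sigma=wL\oplus C$ with $C\coloneqq C_\sigma\cap\ker\psi\neq0$.
  The link of~$\sigma$ in $W(P,w)$ meets $W(\ker\psi)$ in $W(C)$, which is $(n-1)$-connected.
  Hence the pair $(W(P,w),W(\ker\psi))$ is $n$-connected.
  In particular, $W(P,w)$ is $(n-1)$-connected, for all $P$ and~$w$.

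  Next let $\sigma$ be a simplex of $W^+(P,w)$ without vertices in $W(P,w)$.
  Its link in $W^+(P,w)$ meets $W(P,w)$ in $W(C_\sigma,\pi_\sigma(w))$.
  This is $(n-1)$-connected by the previous paragraph.
  So the pair $(W^+(P,w),W(P,w))$ is $n$-connected as well.

  A map from a sphere of dimension at most~$n$ to $W(P)$ lands in a finite subcomplex.
  By Lemma~\ref{lem:general_position}, applied to the identity of~$P$ and the maps~$\pi_\sigma$, this subcomplex is contained in some $W^+(P,w)$.
  So the map is homotopic to one into the link of $(w,\psi)$, and hence null-homotopic.
\end{proof}

\begin{lemma}
  \label{lem:stabilisers}
  The group $\Gamma(P)$ acts transitively on the $q$-simplices of $W(P)$.
  The setwise stabiliser of a $q$-simplex~$\sigma$ is $\Gamma(C_\sigma)\times\mathfrak S_{q+1}$, where $\mathfrak S_{q+1}$ is the symmetric group.
\end{lemma}

\begin{proof}
  The stabiliser in $\Aut_L(P)$ is $\Aut_L(C_\sigma)\times\mathfrak S_{q+1}$.
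  The index of~$P$ vanishes on the finite factor and restricts to the index of~$C_\sigma$ on the other.
  This gives the second claim.
  For two $q$-simplices $\sigma,\tau$, the modules $C_\sigma$ and~$C_\tau$ are nonzero and have the same class in $K_0(L)$.
  So they are isomorphic, and an automorphism of~$P$ maps $\sigma$ to~$\tau$.
  By Lemma~\ref{lem:index}, we may correct its index by an automorphism of~$C_\sigma$.
\end{proof}

\section{The finiteness theorem}
\label{sec:main}

We now combine the two complexes.
The first ingredient is a standard consequence of finite domination (compare~\cite{Wall}).

\begin{lemma}
  \label{lem:retract}
  Let $n\ge1$.
  If $BG$ is a homotopy retract of a CW complex~$Z$ with finite $n$-skeleton, then $G$ is of type~$\F_n$.
\end{lemma}

\begin{proof}
  We may assume $Z$ connected.
  The group~$G$ is a retract of $\pi_1(Z)$.
  So it is finitely generated, and it is finitely presented if $n\ge2$.
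  For $i<n$, homology $H_i(Z;-)$ with local coefficients commutes with products.
  So does its natural retract $H_i(G;-)$.
  Hence $H_i(G;\prod\Z G)=0$ for $0<i<n$ and all products of copies of~$\Z G$.
  For a finitely generated group, this is the Bieri--Eckmann criterion~\cite{BE} for type~$\mathrm{FP}_n$.
  A finitely presented group of type~$\mathrm{FP}_n$ is of type~$\F_n$.
\end{proof}

\begin{proposition}
  \label{pro:Gamma}
  The group $\Gamma(P)$ is of type~$\F_\infty$ for all $P\neq0$.
\end{proposition}

\begin{proof}
  Every group is of type~$\F_0$.
  Let $n\ge1$ and assume that $\Gamma(P)$ is of type~$\F_{n-1}$ for all $P\neq0$.
  Fix $P\neq0$ and put $\Gamma=\Gamma(P)$ and $W=W(P)$.
  A vertex of~$W$ gives a decomposition $P=C\oplus L$.
  The $0$-skeleton $W^{(0)}$ is $\Gamma/\Gamma(C)$ by Lemma~\ref{lem:stabilisers}.

  Choose a model~$Y_*$ of~$C$ and put $\Mod=\Mod(P,Y_*\oplus\Sigma)$.
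  Proposition~\ref{pro:corner} gives a contractible $\Gamma(C)$-space~$\mathcal T$ with an equivariant map to~$\Mod$.
  This induces $\Gamma$-maps
  \[
    \Mod\longleftarrow\Gamma\times_{\Gamma(C)}\mathcal T\longrightarrow W^{(0)}\subseteq W.
  \]
  Let $D$ be the double mapping cylinder of these maps to $\Mod$ and~$W$.
  Let $D_q\subseteq D$ be the one formed with the $q$-skeleton of~$W$.
  Since $W$ is contractible, the composite $W_{h\Gamma}\to D_{h\Gamma}\to B\Gamma$ is a homotopy equivalence.
  So $B\Gamma$ is a homotopy retract of~$D_{h\Gamma}$.
  By Lemma~\ref{lem:retract}, it remains to show that $D_{h\Gamma}$ has a finite $n$-skeleton up to homotopy.

  The map $\Gamma\times_{\Gamma(C)}\mathcal T\to W^{(0)}$ is a homotopy equivalence because $\mathcal T$ is contractible.
  Hence $(D_0)_{h\Gamma}\simeq\Mod_{h\Gamma}$.
  This has a finite $n$-skeleton up to homotopy by Proposition~\ref{pro:finite}.
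  Now let $q\ge1$ and let $\sigma$ be a $q$-simplex of~$W$.
  By Lemma~\ref{lem:stabilisers}, we get $(D_q)_{h\Gamma}$ from $(D_{q-1})_{h\Gamma}$ by attaching a $q$-disc bundle over the classifying space of $\Gamma(C_\sigma)\times\mathfrak S_{q+1}$ along its sphere bundle.
  By the induction hypothesis, this classifying space may be chosen with finite $(n-1)$-skeleton.
  Each of its $j$-cells contributes one cell of dimension $q+j$.
  So only finitely many cells of dimension at most~$n$ are added for each~$q$, and none for $q>n$.
\end{proof}

\begin{theorem}
  \label{the:main}
  Let $k$ be a finite field and let $E$ be a finite graph such that $L_k(E)$ is purely infinite simple.
  Let $P$ be a nonzero finitely generated projective $L_k(E)$-module.
  Then any subgroup of $\Aut(P)$ that contains the commutator subgroup is of type~$\F_\infty$.
  In particular, $\GL_m(L_k(E))$ and its commutator subgroup are of type~$\F_\infty$ for all $m\ge1$.
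\end{theorem}

\begin{proof}
  The statement about $\Aut(P)$ is invariant under Morita equivalence.
  So we may assume that $B$ is strictly positive by Lemma~\ref{lem:positive}.
  Put $G=\Aut(P)$.
  By Proposition~\ref{pro:facts}, $G/[G,G]$ is finitely generated, and its rank is the nullity of~$B$.
  By Lemma~\ref{lem:index}, its quotient $G/\Gamma(P)$ is free Abelian of the same rank.
  So $[G,G]$ has finite index in $\Gamma(P)$.
  It is of type~$\F_\infty$ by Proposition~\ref{pro:Gamma}.
  Any subgroup containing $[G,G]$ is an extension of a finitely generated Abelian group by $[G,G]$.
  So it is of type~$\F_\infty$ as well.
\end{proof}

\section{Examples: Leavitt algebras and simple groups}
\label{sec:examples}

In this section, we spell out two consequences of Theorem~\ref{the:main}.
The graph with one vertex and $d\ge2$ loops gives the Leavitt algebra $L_k(1,d)$.
Here $B=(d-1)$ is already strictly positive, and the index vanishes.

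\begin{corollary}
  Let $k$ be any field, $d\ge2$ and $m\ge1$.
  If $k$ is finite, then $\GL_m(L_k(1,d))$ is of type~$\F_\infty$.
  If $k$ is infinite, then it is not finitely generated.
\end{corollary}

\begin{proof}
  The first claim is a case of Theorem~\ref{the:main}.
  The algebra has a $k$-basis of monomials that contains~$1$ and has integer structure constants (see~\cite{AAS}).
  The matrices in a finitely generated subgroup have all their coefficients in a finitely generated subring $k_0\subseteq k$.
  If $k$ is infinite, then $k_0\neq k$.
  So the subgroup misses some scalar matrix.
\end{proof}

\begin{remark}
  All groups $\GL_m(L_{\mathbb F_2}(1,2))$ are isomorphic to the unit group of $L_{\mathbb F_2}(1,2)$.
  So this unit group contains the non-sofic group mentioned in the introduction, and it is a non-sofic group of type~$\F_\infty$.
\end{remark}

Let $\EL_m(L)$ denote the subgroup of $\GL_m(L)$ generated by the elementary matrices.

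\begin{corollary}
  Let $L=L_k(E)$ be as in Theorem~\textup{\ref{the:main}} and let $m\ge3$.
  The quotient of $\EL_m(L)$ by its centre is an infinite simple group of type~$\F_\infty$ with Kazhdan's property~\textup{(T)}.
\end{corollary}

\begin{proof}
  Over a purely infinite simple ring, the elementary and the invertible diagonal matrices generate~$\GL_m$ (see \cite[Section~2]{AGP}).
  By Whitehead's Lemma, $\EL_m(L)$ is therefore normal with Abelian quotient.
  So it is of type~$\F_\infty$ by Theorem~\ref{the:main}.
  Its centre consists of scalar matrices over the centre~$k$ of~$L$.
  Thus the centre is finite, and the quotient is infinite and of type~$\F_\infty$.

  The group $\EL_m(R)$ has property~(T) for any finitely generated unital ring~$R$ and $m\ge3$ by~\cite{EJ}, and this passes to quotients.
  Finally, $L$ is an exchange ring by~\cite{Ara}.
  For a simple exchange ring and $m\ge3$, any subgroup of~$\GL_m$ normalised by~$\EL_m$ is central or contains~$\EL_m$ by~\cite{Preusser}.
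  This gives simplicity.
\end{proof}

\end{document}
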